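# Subdiffusive fluctuations for the frog model with random initial configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(0,x)$ be the time at which the frog model on $\mathbb Z^d$, $d\ge2$, first reaches $x$, and let $\mu$ be its time constant. We prove that $T(0,x)-\mu(x)$ is of order at most $|x|^{1/2-\varepsilon}$, where $\varepsilon>0$ depends only on $d$. The bound holds in every direction and for every initial distribution of finite mean, including every Bernoulli density. It requires no information on the asymptotic shape. In particular the variance is $O(|x|^{1-2\varepsilon})$, whereas the best previous bound was $O(|x|/\log|x|)$. We also obtain a subdiffusive rate in the shape theorem and a pathwise form of the Lipschitz-type estimate of Can, Kubota and Nakajima.

## 1. Introduction

The frog model describes an epidemic on $\mathbb Z^d$. Active particles perform independent simple random walks and wake every sleeping particle they meet. The time needed to reach a distant site grows linearly with the distance, at a rate given by the time constant. This paper concerns the error in that approximation. Adding independent delays along a fixed route gives a square-root error. For $d\ge2$, competition between routes should lower the exponent, but so far only a logarithm has been gained. We prove that the exponent is smaller than $1/2$, by an amount that does not depend on the density of frogs.

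### 1.1. The model

Let $d\ge2$, let $|\cdot|$ be the $\ell^1$-norm, and let $\Phi$ be a law on $\{0,1,2,\dots\}$ with $\Phi(\{0\})<1$. Place $\omega(y)$ frogs at each $y\in\mathbb Z^d$, where the $\omega(y)$ are i.i.d. with law $\Phi$. Call $y$ *occupied* if $\omega(y)\ge1$. Each frog carries an independent discrete-time simple random walk started at its site.

Let $\tau(y,y')$ be the first time at which one of the $\omega(y)$ walks from $y$ is at $y'$, with $\tau=\infty$ if there is no such time. The *first passage time* is
$$T(y,y')=\inf\Big\{\sum_{i=1}^{m}\tau(y_{i-1},y_i):\ m\ge1,\ y_0=y,\ y_m=y'\Big\}.$$
Write $\mathbb P_0=\mathbb P(\,\cdot\mid\omega(0)\ge1)$. By [3, 4], there is a norm $\mu\ge|\cdot|$, invariant under the symmetries of the lattice, such that $T(0,jx)/j\to\mu(x)$ holds $\mathbb P_0$-a.s. for each $x\in\mathbb Z^d$. It is called the *time constant*. The shape theorem says that $\mathcal B(s)=\{x:T(0,x)\le s\}$, divided by $s$, approaches the *asymptotic shape* $\mathcal B=\{\mu\le1\}$.

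When $\Phi$ is Bernoulli with parameter $r$, we write $\mu_r$. Can, Kubota and Nakajima [8, Theorem 1.1] proved that for each $r_0\in(0,1)$ there are $A_1,A_2>0$ with
$$A_1(q-p)|x|\le\mu_p(x)-\mu_q(x)\le A_2(q-p)|x|,\qquad r_0\le p<q\le1. \tag{1.1}$$

### 1.2. Main result

**Theorem 1.1.** *For every $d\ge2$ there is $\varepsilon=\varepsilon(d)>0$ with the following property. If $\Phi$ has finite mean, then there is $A<\infty$ such that for all $x\in\mathbb Z^d\setminus\{0\}$ and $s\ge1$,*
$$\mathbb P_0\big(|T(0,x)-\mu(x)|>As|x|^{1/2-\varepsilon}\big)\le A\,e^{-(\log s)^3}.$$
*In particular, under $\mathbb P_0$ the variance of $T(0,x)$ is $O(|x|^{1-2\varepsilon})$ and its mean is $\mu(x)+O(|x|^{1/2-\varepsilon})$. The constant $A$ depends only on $d$, a lower bound for $\Phi([1,\infty))$ and an upper bound for the mean of $\Phi$.*

The first consequence is a rate in the shape theorem.

**Corollary 1.2.** *If $\Phi$ has finite mean, then $\mathbb P_0$-a.s., for all large $s$,*
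$$(s-s^{1/2-\varepsilon})\mathcal B\cap\mathbb Z^d\subset\mathcal B(s)\subset(s+s^{1/2-\varepsilon})\mathcal B.$$

For the second, couple the Bernoulli models as follows. Take i.i.d. uniform variables $U_y$ on $[0,1]$, and put a frog at $y$ when $U_y\le r$ or $y=0$. Use the same walks for all $r$, and call the passage time $T_r$.

**Corollary 1.3.** *Almost surely, for all but finitely many $x$ and all $r_0\le p<q\le1$,*
$$A_1(q-p)|x|-|x|^{1/2-\varepsilon}\le T_p(0,x)-T_q(0,x)\le A_2(q-p)|x|+|x|^{1/2-\varepsilon}.$$

Thus a single passage time detects changes of density that are polynomially smaller than $|x|^{-1/2}$.

We now discuss earlier work. Kubota [15] proved concentration around the mean at essentially the scale $|x|^{1/2}$. For one frog per site, Can and Nakajima [10] bounded the variance by $C|x|/\log|x|$, and the recent paper [9] still records sublinear variance as the state of knowledge. Dimension one behaves differently: central limit theorems hold there for continuous-time versions of the model [11].

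These results parallel those for first-passage percolation due to Kesten [14], Alexander [2] and Benjamini, Kalai and Schramm [7]. For continuum first-passage percolation with rotational symmetry, a power saving was obtained by Basu, Sidoravicius and Sly [6] in the plane and by Armstrong and Bou-Rabee [5] in all dimensions. These two papers are the closest to ours, and like them we gain a constant factor at each scale. Rotational symmetry makes the limit shape a Euclidean ball. The frog model has no such symmetry, so our proof has to allow for corners and flat pieces.

Several other ideas are borrowed. Averaging over translations comes from [7], the convexity argument for the mean from [2], and the modified and truncated passage times from [15]. Counting the regions met by an orthogonal expansion, scale by scale, is familiar from noise sensitivity [12]. Approximating caps of a convex body by ellipsoids is standard in convex geometry.

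Our $\varepsilon$ is very small. We do not approach the fluctuation exponent $1/3$ predicted for $d=2$, and we prove no lower bound.

### 1.3. Organization of the paper

Section 2 localizes the passage time and proves a rough bound with exponent $0.8$. Section 3 reduces Theorem 1.1 to three propositions. Together they say that a bound with exponent close to $1/2$, assumed at all scales, improves itself by a factor $4$.

Section 4 constructs cells adapted to the unknown norm $\mu$ and proves two of the propositions. Section 5 proves the remaining one by comparing the influences of slabs at successive scales. Its main device is to insert a fresh slab into the environment. An optimal route may run in a direction where any sideways correction is expensive, and the inserted slab gives it room to move.

Throughout, $B(y,u)$ is the lattice $\ell^1$-ball. The constants $C,c>0$ depend only on $d$. The constants $C_\Phi,c_\Phi>0$ may also depend on the two bounds on $\Phi$ named in Theorem 1.1. All of them may change from line to line. The meaning of "$n$ is large" may depend on those bounds and on parameters fixed before $n$.

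## 2. Preliminaries

By [15, Proposition 2.4] (see also [8, Lemma 2.1]) and monotonicity in $\omega$,
$$\mathbb P_0(T(0,y)\ge s)\le C_\Phi e^{-s^{c_\Phi}}\qquad\text{for }s\ge C_\Phi|y|. \tag{2.1}$$
A walk covers distance $u$ in time $C_\Phi u$ with probability exponentially small in $u$, and $\Phi$ has finite mean. Hence
$$\mathbb P\big(\tau(y,y')=T(y,y')<\infty\big)\le C_\Phi e^{-|y'-y|^{c_\Phi}}. \tag{2.2}$$

Let $y^*$ be the occupied site nearest to $y$, with ties broken by a fixed order on $y^*-y$. We have $T(0,x)\le T(0,x^*)+T(x^*,x)$. We also have $T(0,x^*)\le T(0,x)+T(z,x^*)$, where $z$ starts the last hop of an optimal sequence from $0$ to $x$. So (2.1), (2.2) and a union bound give
$$\mathbb P_0\big(|T(0,x)-T(0,x^*)|>s\big)\le C_\Phi e^{-s^{c_\Phi}}. \tag{2.3}$$

**Convention.** From now on, for $y,y'\in\mathbb R^d$, the symbol $T(y,y')$ stands for $T(\lfloor y\rfloor^*,\lfloor y'\rfloor^*)/\mu(e_1)$, and $\mu$ stands for $\mu/\mu(e_1)$. Here $e_1$ is the first coordinate vector.

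The new $T$ is a.s. finite and satisfies the triangle inequality. It is a translation-covariant function of the i.i.d. *environment* $\xi=(\xi_y)$, where $\xi_y$ records $\omega(y)$ and the increments of the walks at $y$. By symmetry and convexity, $|v|/d\le\mu(v)\le|v|$. Put
$$\Delta(y,y')=T(y,y')-\mu(y'-y),\qquad f(v)=\mathbb E\Delta(0,v).$$
By (2.1), (2.3) and the subadditive ergodic theorem, $f(v)\ge0$ and $f(jv)/j\to0$ for $v\in\mathbb Z^d$. On $\mathbb R^d$ we have $f\ge-d$ and $|f(v)-f(v')|\le C_\Phi(|v-v'|+1)$.

**Lemma 2.1.** *For each $b\ge1$ there is a translation-covariant function $T_b(y,y')\in[0,\infty]$ of the environment in $B(y,C_\Phi b)$ such that the following holds. Except with probability $C_\Phi e^{-b^{c_\Phi}}$, a given site $y$ is $b$-regular, meaning that for all $y'\in\mathbb Z^d$:*

- *(a) $T(y,y')\le C_\Phi(|y'-y|\vee b)$, and $T(y,y')\ge c_\Phi|y'-y|$ if $|y'-y|\ge b$;*
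- *(b) $T(y,y')=T_b(y,y')$ if $|y'-y|\le2b$;*
- *(c) if $|y'-y|>2b$, there is a site $z$ with $b\le|z-y|\le2b$ and $T(y,y')=T(y,z)+T(z,y')$.*

*Proof.* Take $y=0$ and $b$ large, and use the original passage times for a moment. By (2.1), (2.2) and union bounds, the following hold outside an event of the stated probability:

- $|v^*-v|\le(|v|\vee b)/8$ for all sites $v$;
- $T(z,z')\le C_\Phi(|z'-z|\vee b)$ for every occupied $z\in B(0,b)$ and every $z'$;
- $T(z,z')<\tau(z,z')$ for such $z,z'$ whenever $|z'-z|\ge b$.

Frogs move at unit speed, so (a) follows. If $|y'|\le2b$, an optimal sequence from $0^*$ to $y'^*$ stays in $B(0,C_\Phi b)$. Hence (b) holds when $T_b$ is computed after deleting all frogs outside that ball (with $T_b=0$ if none remain). For (c), let $z$ be the first site with $|z|\ge b$ on an optimal sequence from $0^*$ to $y'^*$. It is occupied, and the hop into it is shorter than $b$. ∎

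At scale $n$ we always take $b=n^{1/(100d)}$. For large $n$, the function $T_b(y,\cdot)$ then depends only on $B(y,n^{0.01})$.

Suppose all sites of $B(0,n^{1.01})$ are $b$-regular. Iterating (c) joins any two sites $y,y'\in B(0,Cn)$ by a *chain* $y=y_0,\dots,y_m=y'$ with
$$|y_i-y_{i-1}|\le2b,\qquad T(y,y')=\sum_iT(y_{i-1},y_i)=\sum_iT_b(y_{i-1},y_i).$$
By (a), every step but the last takes time at least $c_\Phi b$. So $m\le C_\Phi n/b$, the chain stays in $B(0,C_\Phi n)$, and $y_0,\dots,y_{m-1}$ are distinct. By the triangle inequality, $T$ is additive along every subsequence of a chain.

The next lemma is a form of Alexander's argument [2].

**Lemma 2.2.** *If $x=\sum_i\lambda_iv_i$ is a finite sum with $\lambda_i\ge0$ and $|v_i|\le\ell$, then*
$$\mathbb ET(0,x)\le\sum_i\lambda_i\big(\mathbb ET(0,v_i)+C_\Phi\big)+\sup_{|v|\le d\ell}f(v)+C_\Phi.$$

*Proof.* Minimizing the sum on the right over nonnegative $\lambda_i$ with $\sum\lambda_iv_i=x$ is a linear program. So we may assume that at most $d$ coefficients are nonzero. Write $x=\sum\lfloor\lambda_i\rfloor v_i+v$, so that $|v|\le d\ell$. Now use the triangle inequality together with
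$$\mu(v)\le\sum(\lambda_i-\lfloor\lambda_i\rfloor)\big(\mathbb ET(0,v_i)+d\big).\qquad∎$$

**Lemma 2.3.** *For $v\in\mathbb Z^d\setminus\{0\}$ and $s\ge1$, we have $\mathbb P(|\Delta(0,v)|>s|v|^{0.8})\le C_\Phi e^{-s^{c_\Phi}}$.*

*Proof.* Let $|v|\le n$. Consider sequences from $0$ to $v$ in $B(0,n^{1.01})$ with at most $C_\Phi n$ steps, each of length at most $2b$, whose steps start at distinct sites. Let $\tilde T$ be the least value of $\sum_i\min\{T_b(y_{i-1},y_i),2C_\Phi b\}$ over these sequences. When the whole ball is regular, $\tilde T=T(0,v)$.

Using a sequence that is optimal for $\xi$, we get for every $\xi'$
$$\tilde T(\xi')\le\tilde T(\xi)+\sum_ya_y\mathbf 1_{\{\xi_y\ne\xi'_y\}},\qquad a_y=2C_\Phi b\cdot\#\{i:|y_{i-1}-y|\le C_\Phi b\}.$$
Here $\sum a_y^2\le C_\Phi b^{2d+2}n\le n^{1.04}$ for large $n$. Talagrand's convex distance inequality [16] then says that $\tilde T$ deviates from its median by more than $un^{0.52}$ with probability at most $4e^{-u^2/4}$. Therefore
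$$\mathbb P\big(|T(0,v)-\mathbb ET(0,v)|>n^{0.6}\big)\le C_\Phi e^{-n^{c_\Phi}}. \tag{2.4}$$

Next let $|x|=n$ be large and $\ell=n^{0.8}$. Cut a chain from $0$ to $2x$ into at most $C_\Phi n/\ell$ pieces with displacements $|v_i|\le\ell$. Apply (2.4) to $T(0,2x)$, and at scale $\ell$ to all pairs of sites in $B(0,n^{1.01})$ within distance $\ell$. With positive probability, this gives
$$\sum_i\mathbb ET(0,v_i)\le\mathbb ET(0,2x)+C_\Phi n\ell^{-0.4}.$$
Lemma 2.2 with $\lambda_i=1/2$ yields $f(x)\le f(2x)/2+C_\Phi n^{0.8}$. Iterating, and using $f(2^jx)/2^j\to0$, we obtain $f(x)\le C_\Phi|x|^{0.8}$.

This bound and (2.4) prove the lemma for $s\le C_\Phi|v|^{0.2}$. For larger $s$, use Lemma 2.1(a). ∎

Let $\mathcal R_n$ be the event that all sites of $B(0,n^{1.01})$ are $b$-regular and that $|\Delta|\le n^{0.85}$ for all pairs of them. Then $\mathbb P(\mathcal R_n^c)\le C_\Phi e^{-n^{c_\Phi}}$. On $\mathcal R_n$, if $z$ precedes $z'$ on a chain from $y$ to $y'$, then
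$$\mu(z-y)+\mu(z'-z)+\mu(y'-z')\le\mu(y'-y)+4n^{0.85}. \tag{2.5}$$
In particular, a chain from $0$ to $x$ with $|x|=n$ stays in $B(0,Cn)$. For fixed $\eta\in(0,1)$ and large $n$, we can cut it into pieces whose displacements, apart from the last, have length between $\eta n/2$ and $\eta n$. Each such piece takes time at least $c\eta n$. So the cut points $0=y_0,\dots,y_N=x$ satisfy
$$N\le C/\eta,\qquad|y_i-y_{i-1}|\le\eta n,\qquad|y_j-y_i|\ge c(j-i)\eta n\quad(i<j<N). \tag{2.6}$$

## 3. Proof of the main result

Set $\psi(s)=e^{-(\log s)^3}$ for $s\ge1$, and
$$\|X\|_\psi=\inf\{a>0:\mathbb P(|X|>as)\le\psi(s)\text{ for all }s\ge1\}.$$
Lemma 2.3 gives
$$\|\Delta(0,v)\|_\psi\le C_\Phi|v|^{0.8},\qquad v\in\mathbb Z^d\setminus\{0\}. \tag{3.1}$$

Fix $\alpha\in[0.4,0.5)$. Given $n\ge1$ and $t>0$, write
$$t(u)=t\max\{(u/n)^\alpha,(u/n)^{0.8}\}.$$
Call the pair $(n,t)$ *admissible* if $t\ge n^\alpha$ and $\|\Delta(0,v)\|_\psi\le t(|v|)$ for all $v\in\mathbb Z^d\setminus\{0\}$. In that case $(n',t(n'))$ is admissible for every $n'\ge1$.

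We will often use that $\lambda t(u)\le t(\lambda u)\le\lambda^\alpha t(u)$ for $\lambda\le1$, and that $t(\lambda u)\le\lambda^{0.8}t(u)$ for $\lambda\ge1$. Since $t(1)\ge1$, admissibility also gives, for real points,
$$\mathbb P\big(|\Delta(y,y')|>Cs\,t(|y'-y|+1)\big)\le\psi(s),\qquad\|\Delta(y,y')\|_4\le Ct(|y'-y|+1). \tag{3.2}$$

Define
$$\phi(v)=\inf_{1\le\lambda\le2}\lambda^{-1}\mathbb ET(0,\lambda v),$$
so that $\mu(v)-d\le\phi(v)\le\mathbb ET(0,v)$. In the next three propositions, $(n,t)$ is admissible, $n$ is large, and $x\in\mathbb Z^d$ has $|x|=n$.

**Proposition 3.1.** *For each $\delta>0$ there is $\alpha_1(d,\delta)<1/2$ such that, if $\alpha\ge\alpha_1$, then $\mathbb E(\phi(v)-T(0,v))^+\le\delta t$ for all $|v|\le n$.*

**Proposition 3.2.** *For each $\delta>0$ there is $\alpha_2(d,\delta)<1/2$ such that, if $\alpha\ge\alpha_2$, then $f(x)\le\delta t$.*

**Proposition 3.3.** *There is $s_0=s_0(d)$ such that $\mathbb P(|\Delta(0,x)|>st/4)\le\psi(s)$ for all $s\ge s_0$.*

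Their proofs are given in Sections 4 and 5. All three follow from (3.1) when $t>n^{0.85}$, so in those sections we assume $t\le n^{0.85}$.

*Proof of Theorem 1.1.* Take $\delta=\psi(s_0)/16$ and $\alpha=\max\{0.4,\alpha_1,\alpha_2\}$. These depend only on $d$. For an admissible pair with $n$ large, Propositions 3.1 and 3.2 give
$$\mathbb E|\Delta(0,x)|=f(x)+2\mathbb E\Delta(0,x)^-\le4\delta t.$$
By Markov's inequality, the bound of Proposition 3.3 then holds for $1\le s\le s_0$ as well. So there is $n_0$ such that
$$\|\Delta(0,x)\|_\psi\le t/4\quad\text{whenever $(n,t)$ is admissible and }|x|=n\ge n_0. \tag{3.3}$$

For $\kappa>0$, let $w_\kappa(u)=\max\{u^\alpha,\kappa u^{0.8}\}$ and
$$a_\kappa=\sup_{v\ne0}\|\Delta(0,v)\|_\psi/w_\kappa(|v|).$$
This is finite by (3.1). Suppose $a_\kappa\ge1$, and choose $x$ at which the ratio exceeds $a_\kappa/2$. The pair $(|x|,a_\kappa w_\kappa(|x|))$ is admissible, so (3.3) forces $|x|<n_0$. Then (3.1) gives $a_\kappa\le C_\Phi n_0^{0.8}$, uniformly in $\kappa$. Letting $\kappa\downarrow0$, we conclude that
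$$\|\Delta(0,v)\|_\psi\le C_\Phi|v|^\alpha\qquad\text{for all }v\ne0. \tag{3.4}$$
By (2.3), the theorem follows with $\varepsilon=(1/2-\alpha)/2$. ∎

*Proof of Corollaries 1.2 and 1.3.* We return to the original passage time. By (3.4), (2.3) and the Borel–Cantelli lemma, a.s. $|T(0,x)-\mu(x)|\le|x|^{1/2-3\varepsilon/2}$ for all but finitely many $x$. This implies Corollary 1.2.

The constants are uniform over $r\in[r_0,1]$. Hence the same bound holds simultaneously for all $r$ in a grid of mesh at most $1/|x|$. By monotonicity of $T_r$ in $r$ and by (1.1), it extends to all $r\in[r_0,1]$ at the cost of an additional $A_2$. Applying (1.1) once more gives Corollary 1.3. ∎

## 4. Bounds for the tails and the mean

### 4.1. Uniform estimates in adapted cells

The following lemma takes the place of a curvature assumption.

**Lemma 4.1.** *Let $x\in\mathbb R^d$ and $0<\theta\le\mu(x)$. There are a linear functional $h$ and a Euclidean norm $\|\cdot\|$ such that $g=\mu-h$ satisfies:*

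- *(i) $c\theta|v|/|x|\le\|v\|\le g(v)\le2|v|$ for all $v$;*
- *(ii) $g(\lambda x+z)\le2\lambda\theta$ whenever $\lambda\ge0$ and $\|z\|\le\lambda\theta/(2d)$.*

We say that $(h,\|\cdot\|)$ is *adapted* to $(x,\theta)$. Note that $g$ is subadditive and positively homogeneous.

*Proof.* Let $\mathcal C$ be the set of linear functionals $p\le\mu$ with $p(x)\ge\mu(x)-\theta$. Choose $p_0\in\mathcal C$ with $p_0(x)=\mu(x)$. For every $p\le\mu$, the set $\mathcal C$ contains $p_0+\frac{\theta}{2\mu(x)}(p-p_0)$. So $\mathcal C$ is a convex body, and its width in direction $v$ is at least $\theta\mu(v)/\mu(x)$.

By John's theorem [13], there are $h$ and a centered ellipsoid $E$ with $h+E\subset\mathcal C\subset h+dE$. Put $\|v\|=\max_{p\in E}p(v)$. Then $\mu\ge h+\|\cdot\|$ and $2d\|v\|\ge\theta\mu(v)/\mu(x)$, which gives (i).

For (ii), take $\lambda=1$ and a linear $p\le\mu$. If $p\in\mathcal C$, then $(p-h)(x+z)\le\theta+d\|z\|\le2\theta$. Otherwise, let $p'$ be the point of the segment $[p_0,p]$ with $p'(x)=\mu(x)-\theta$. Then
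$$(p'-p_0)(x+z)\le-\theta+2d\|z\|\le0.$$
Hence $p(x+z)\le p_0(x+z)$, and we are back in the first case. Maximizing over $p$ proves (ii). ∎

From now on, $(n,t)$ and $x$ are as in Section 3, and $(h,\|\cdot\|)$ is adapted to $(x,t)$. Let $D(y,y')=T(y,y')-h(y'-y)$. Given $M,\sigma\ge1$ and $\rho\in[1/n,1]$, put
$$w=\rho x,\qquad\mathcal K=\{y:\|y\|\le Mt\},\qquad\mathcal E(u)=C\sigma\,t(u+\rho n).$$

**Lemma 4.2.** *There are a deterministic set $\mathcal N$ of at most $(CM/\rho)^d$ points and deterministic maps $y\mapsto y^\pm\in\mathcal N$ with*
$$\|y^\pm-(y\pm w/4)\|\le\rho t/(100d)$$
*such that the following holds. On an event $\mathcal U(M,\rho,\sigma)$ of probability at least $1-(CM/\rho)^{2d}\psi(\sigma)$, all $y,y'\in\mathcal K$ satisfy*
$$D(y,y^+)\le\mathcal E(0),\qquad D(y^-,y)\le\mathcal E(0), \tag{4.1}$$
$$T(y,y'+w)\le\mu(y'-y)+\mu(w)+\mathcal E(|y'-y|), \tag{4.2}$$
$$T(y,y')\ge\mu(y'-y+w)-\mu(w)-\mathcal E(|y'-y|), \tag{4.3}$$
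$$D(y,y')\ge\|y'-y\|-\mathcal E(|y'-y|). \tag{4.4}$$

*Proof.* Choose $j_1$ with $1\le2^{-j_1}\rho n<2$. For $0\le j\le j_1$, let $\mathcal N_j$ be a maximal $2^{-j}\rho t/(100d)$-separated subset of the ball $\{\|y\|\le(M+3)t\}$. Let $\pi_j$ map each point to a nearest point of $\mathcal N_j$. Set $\mathcal N=\mathcal N_0$ and $y^\pm=\pi_0(y\pm w/4)$.

Let $\mathcal U$ be the event that
$$|\Delta(a,a')|\le C\sigma2^{j/10}\,t(|a'-a|+1)$$
holds for every $j$ and all $a,a'\in\bigcup_{i\le j}\mathcal N_i$, and also, with $j=j_1$, for all sites $a,a'\in B(0,CMn)$. At level $j$ there are at most $(CM2^j/\rho)^{2d}$ pairs. Since $\psi(\sigma2^{j/10})\le\psi(\sigma)\psi(2^{j/10})$, the probability bound follows from (3.2).

Let $\|y\|\le(M+2)t$ and $a_j=\pi_j(y+2^{-j}w/4)$. The vector $a_j-a_{j+1}$ equals $2^{-j}w/8$ up to an error allowed by Lemma 4.1(ii). So its $g$-value is at most $2^{-j}\rho t$, and its length is at most $C2^{-j}\rho n$. On $\mathcal U$ we get
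$$D(a_{j+1},a_j)\le C\sigma2^{-0.3j}\,t(\rho n).$$
Since $|a_{j_1}-y|\le C$, the same bound with $j=j_1$ holds for $D(y,a_{j_1})$. Summing over $j$ proves the first half of (4.1), even for $\|y\|\le(M+2)t$. The second half is proved in the same way.

For (4.2), travel from $y$ to $y^+$, then to $(y'+w)^-$, then to $y'+w$. The middle displacement is $y'-y+w/2+z$ with $\|z\|\le\rho t/(50d)$, so its $g$-value is at most $g(y'-y)+\rho t$. Hence $D(y,y'+w)\le g(y'-y)+\mathcal E(|y'-y|)$. Since $h(w)\le\mu(w)$, this gives (4.2).

For (4.3), use $D(y,y')\ge D(y^-,y'^+)-2\mathcal E(0)$. For another $z$ of the same size,
$$g(y'^+-y^-)=g(y'-y+w/2+z)\ge g(y'-y+w)-g(w/2-z)\ge g(y'-y+w)-\rho t.$$
So $D(y,y')\ge g(y'-y+w)-\mathcal E(|y'-y|)$, which implies (4.3). It also implies (4.4), because $g\ge\|\cdot\|$ and $\|w\|\le2\rho t$. ∎

**Lemma 4.3.** *There is $C_1=C_1(d)$ such that, with $M=C_1\sigma$, every chain from $0$ to $x$ lies in $\frac12\mathcal K$ on the event*
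$$\mathcal G(\rho,\sigma)=\mathcal U(M,\rho,\sigma)\cap\mathcal R_n\cap\{|\Delta(0,x)|\le\sigma t\}.$$

*Proof.* Suppose not, and let $y$ be the first point of the chain outside $\frac12\mathcal K$. Steps have $\|\cdot\|$-length at most $4b\le t$, so $y\in\mathcal K$. Also $|y|\le Cn$. By (4.4),
$$\|y\|-C\sigma t\le D(0,y)+D(y,x)=D(0,x)\le2t+\sigma t.$$
This is impossible when $C_1$ is large. ∎

### 4.2. Proof of Proposition 3.3

For $s>n$ the claim follows from Lemma 2.3. So let $s\le n$, in which case $\mathbb P(\mathcal R_n^c)\le\psi(s)^2$. Fix a large integer $m$, depending only on $d$, and let $\ell=n/m$.

For $|y'-y|\le\ell$, let $T^{\rm loc}(y,y')$ be the least sum of $T_b$ along sequences from $\lfloor y\rfloor$ to $\lfloor y'\rfloor$ in $B(y,C\ell)$ with steps of length at most $2b$. It depends only on the environment in $B(y,2C\ell)$. By (2.5), it equals $T(y,y')$ on $\mathcal R_n$ whenever $|y|\le Cn$.

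*Upper tail.* We have $\Delta(0,x)\le\sum_{i=1}^m\Delta_i$, where $\Delta_i=\Delta((i-1)x/m,\,ix/m)$. Except with probability $m\psi(2s)$, each $\Delta_i$ is at most $Csm^{-0.4}t$. If the sum then exceeds $st/4$, at least $cm^{0.4}$ of the terms exceed $st/(8m)$. For large $m$, two of these terms are so far apart that their localized versions are independent. By (3.2), the upper tail therefore has probability at most
$$m\psi(2s)+m^2\big(\psi(cs/m)+\psi(s)^2\big)^2+\psi(s)^2.$$

*Lower tail.* Work on $\mathcal G(1/m,2s)$, and suppose $\Delta(0,x)<-st/4$. Then $D(0,x)\le-st/5$ for large $s$. Cut a chain as in (2.6), with $\eta=1/m$. By (4.4), every piece has $-D\le Csm^{-0.4}t$. So at least $cm^{0.4}$ pieces have $-D\ge cst/m$, and two of them start at distance at least $cm^{0.4}\ell$ from each other.

Cover $B(0,Cn)$ by $Cm^d$ balls $\Lambda$ of radius $\ell$. Let $A_\Lambda$ be the event that there are $y\in\Lambda\cap\mathcal K$ and $y'\in\mathcal K$ with $|y'-y|\le\ell$ and
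$$T^{\rm loc}(y,y')-h(y'-y)\le-cst/m.$$
For large $m$, we have shown that two independent events of this form occur. Apply (4.4) with the same $M=2C_1s$ and with $\sigma$ a small multiple of $s/m$. This gives
$$\mathbb P(A_\Lambda)\le(Csm)^{2d}\psi(cs/m)+\psi(s)^2.$$
Also $\mathbb P(\mathcal G(1/m,2s)^c)\le(Csm)^{2d}\psi(2s)+\psi(s)^2$.

Since $m$ is fixed, both $s^C\psi(2s)$ and $s^C\psi(cs/m)^2$ are $o(\psi(s))$ as $s\to\infty$. So each tail has probability at most $\psi(s)/2$ for $s\ge s_0(d)$. ∎

### 4.3. Proof of Proposition 3.2

Here we use Proposition 3.1, which is proved independently in Section 5. It is enough to show that, for small $\delta$ and $\alpha$ close to $1/2$,
$$2f(x/2)\le f(x)+C\delta t. \tag{4.5}$$
Indeed, (4.5) is trivial when $t>n^{0.85}$. We may therefore apply it to $2^jx$ and the admissible pair $(2^jn,t(2^jn))$ for each $j\ge1$. This gives
$$f(x)\le C\delta\sum_j2^{-j}t(2^jn)\le C\delta t.$$

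Take $\eta=\delta^{5/2}$ and $\sigma=\rho^{-1/10}$, so that $\mathcal E(0)\le C\rho^{0.3}t$. Choose $\rho=\rho(d,\delta)$ so small that $\rho^{0.3}\le\eta^2$ and $\mathbb P(\mathcal G(\rho,\sigma)^c)\le\delta^2$. The size of $\mathcal N$ is now bounded in terms of $d$ and $\delta$. So by Proposition 3.1 and Markov's inequality, if $\alpha$ is close enough to $1/2$, then except with probability $\delta^2$,
$$T(a,a')\ge\phi(a'-a)-\delta\eta t\qquad\text{for all }a,a'\in\mathcal N\text{ with }|a'-a|\le n/2. \tag{4.6}$$

Suppose that $\mathcal G(\rho,\sigma)$ and (4.6) both hold. Cut a chain as in (2.6), and let $v_i=y_i^+-y_{i-1}^-$ for $1\le i\le N$. By (4.1) and (4.6),
$$\phi(v_i)-h(v_i)\le D(y_{i-1},y_i)+2\mathcal E(0)+\delta\eta t.$$
Put $v_0=(1+N\rho)x-\sum_{i\ge1}v_i$. This equals $Nw/2$ up to an error of norm at most $N\rho t/(50d)$. Hence $g(v_0)\le N\rho t$ and $|v_0|\le C\eta n$, so $\phi(v_0)-h(v_0)\le C\delta t$. Summing over $i$, we get
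$$\sum_{i=0}^N\phi(v_i)\le(1+N\rho)\mu(x)+\Delta(0,x)+C\delta t.$$

Now $x/2=\sum_iv_i/(2+2N\rho)$ and $|v_i|\le C\eta n$. Apply Lemma 2.2, after replacing each $v_i$ by a multiple that nearly attains the infimum in $\phi(v_i)$. Since $t(C\eta n)\le C\delta t$, we obtain
$$2f(x/2)\le\Delta(0,x)+C\eta|\Delta(0,x)|+C\delta t.$$
This holds with probability at least $1-2\delta^2$. Taking expectations, and using (3.2) and the Cauchy–Schwarz inequality on the remaining event, proves (4.5). ∎

## 5. Estimate for sums of influences

This section proves Proposition 3.1. The main step is a variance bound at points beyond which $f$ does not drop quickly.

**Proposition 5.1.** *Let $J$ be a sufficiently large integer, depending only on $d$. Put $m=2^J$, $K=m^{10}$ and $k=K^J$, and assume $k^{1-2\alpha}\le2$. If $n$ is large and*
$$f((1+\lambda)x)\ge f(x)-J\lambda t-C_\Phi\qquad\text{for all }\lambda\in[0,1], \tag{5.1}$$
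*then $\operatorname{Var}T(0,x)\le2^{-J/4}t^2$.*

As before, this follows from (3.1) when $t>n^{0.85}$.

*Proof of Proposition 3.1.* If $|v|\le\eta n$, then
$$\mathbb E(\phi(v)-T(0,v))^+\le\mathbb E|T(0,v)-\mathbb ET(0,v)|\le C\eta^{0.4}t,$$
which suffices for small $\eta$.

Otherwise, choose $\lambda_0\ge0$ minimizing $f((1+\lambda)v)+\sqrt J\,\lambda\,t(|v|)$ over $\lambda\ge0$, up to an additive error $1$. Since $f\ge-d$ and $f(v)\le Ct(|v|)$, we have $\lambda_0\le C/\sqrt J$. By near-minimality, $x=\lfloor(1+\lambda_0)v\rfloor$ satisfies (5.1) for the admissible pair $(|x|,t(|x|))$. Moreover,
$$T(0,v)\ge T(0,x)-T(v,x),\qquad\mathbb ET(0,x)\ge(1+\lambda_0)\phi(v)\ge\phi(v)+\lambda_0\mu(v)-d.$$
Hence
$$\mathbb E(\phi(v)-T(0,v))^+\le\big(\operatorname{Var}T(0,x)\big)^{1/2}+\mathbb E|\Delta(v,x)|+C\le C\big(2^{-J/8}+J^{-0.2}\big)t.$$
Now choose $J$ large, and then $\alpha_1$ with $k^{1-2\alpha_1}\le2$. ∎

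For the rest of the section, assume the hypotheses of Proposition 5.1 and set
$$F=T(0,x),\qquad\rho=k^{-100},\qquad\sigma=\exp(J^{3/4}).$$
The letter $R$ denotes a factor at most $\sigma^C$, which may change from line to line. Call an environment *good* if it belongs to $\mathcal G(\rho,\sigma)$. Since $\log k\le10J^2$ and $\psi(\sigma)=\exp(-J^{9/4})$, an environment is good except with probability $k^{-100}$.

### 5.1. Inserting a slab

Let $H$ be the linear functional whose coefficients are the integer parts of those of $2d\,h$. From $2|v|\le2d\,\mu(v)$ we get $|v|\le H(v)+2d\,g(v)$. In particular, $n/2\le H(x)\le Cn$.

Suppose that $y$ precedes $y'$ on a chain from $0$ to $x$ in a good environment. By (2.5), $g(y'-y)\le6n^{0.85}$, and so
$$|y'-y|\le H(y'-y)+Cn^{0.85}. \tag{5.2}$$

We call $H(y)$ the *level* of $y$. A *slab* is the set of sites whose level lies in an interval $I$. Its *width* is the length of $I\cap[0,H(x)]$.

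To *insert* $\zeta\in\mathbb Z^d$ at level $a$, where $H(\zeta)\ge0$, we translate the environment at levels $\ge a$ by $\zeta$ and fill the gap with fresh independent variables. The resulting environment again has law $\mathbb P$.

**Lemma 5.2.** *Let $\xi,\xi'$ be good, and let $u\ge\rho n$. Let $I_1<\dots<I_j$, with $j\le2$, be closed intervals that meet $[0,H(x)]$, have width at most $u$, and are at distance at least $n/k$ from each other. Let $\zeta_0=0,\zeta_1,\dots,\zeta_j\in\mathbb Z^d$ satisfy $\|\zeta_i\|\le Ct$ and $|\zeta_i|\le C(u\wedge n)$.*

*Suppose that $\xi'_{y+\zeta_i}=\xi_y$ whenever $H(y)$ lies strictly between $I_i$ and $I_{i+1}$. (For $i=0$ this means below $I_1$, and for $i=j$ it means above $I_j$.) Then*
$$T(0,x+\zeta_j;\xi')\le F(\xi)+\sum_{i=1}^j\big[\mu(\zeta_i-\zeta_{i-1}-2w)+2\mu(w)\big]+Rt(u).$$

*Proof.* Take a chain from $0$ to $x$ in $\xi$. Let $y_i$ be its first point whose level is within $n^{0.1}$ of $I_i$. Let $y_i'$ be the successor of the last such point, or $x$ if there is no successor. By (5.2), the segments from $y_i$ to $y_i'$ are disjoint and in order, and $|y'_i-y_i|\le Cu$.

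Each step outside these segments depends only on a part of $\xi$ that reappears in $\xi'$, translated by the corresponding $\zeta_i$. Both environments are regular, so the translated step takes the same time in $\xi'$.

For the segments themselves, Lemma 4.3 allows us to apply (4.2) in $\xi'$ and (4.3) in $\xi$:
$$\begin{aligned}T(y_i+\zeta_{i-1},y_i'+\zeta_i;\xi')&\le\mu(y_i'-y_i+w)+\mu(\zeta_i-\zeta_{i-1}-2w)+\mu(w)+Rt(u)\\&\le T(y_i,y_i';\xi)+\mu(\zeta_i-\zeta_{i-1}-2w)+2\mu(w)+Rt(u).\end{aligned}$$
The triangle inequality in $\xi'$ finishes the proof. ∎

**Lemma 5.3.** *Let $S$ be a slab of width $u\ge n/(2k)$ with a boundary level $a\in[0,H(x)]$. Let $\xi,\xi'$ each have law $\mathbb P$ and agree outside $S$, and write $F'=F(\xi')$. Then, except on an event of probability $k^{-30}$, both environments are good and $|F-F'|\le Rt(u)$. The exceptional event contributes at most $Ck^{-15}t^2$ to $\mathbb E(F-F')^2$.*

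*Proof.* Insert $\zeta=\lfloor2w\rfloor$ into $\xi'$ at level $a$, and call the result $\xi''$. Let
$$F''=T(0,x+\zeta;\xi''),\qquad Z=F'+2\mu(w)-F''.$$
Lemma 5.2, applied to $\xi',\xi''$ with $I_1=\{a\}$, gives $Z\ge-Rt(\rho n)\ge-Rk^{-40}t$ when both are good. Since $\|Z\|_4\le Ct$, it follows that $\mathbb EZ^-\le Rk^{-40}t$.

On the other hand, (5.1) gives $\mathbb EZ\le2J\rho t+C_\Phi$. Therefore $\mathbb EZ^+\le Rk^{-40}t$. As $t(u)\ge t/(2k)$, we have $Z\le t(u)$ except with probability $Rk^{-39}$.

Now apply Lemma 5.2 to $\xi,\xi''$, taking for $I_1$ the closed interval of levels of $S$. When both are good, $F''\le F+2\mu(w)+Rt(u)$. Together with $Z\le t(u)$, this gives $F'\le F+Rt(u)$. The reverse bound follows by symmetry. The last assertion follows from $\|F-F'\|_4\le Ct$. ∎

### 5.2. Proof of Proposition 5.1

For $1\le j\le J$, divide $[0,H(x)]$ into $K^j$ equal intervals, and extend the first and the last to half-lines. Let $\mathcal P_j$ be the resulting partition of $\mathbb Z^d$ into slabs. Call a slab *interior* if it is neither the first nor the last. With $L_j=n/K^j$, the assumption on $\alpha$ gives
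$$K^jt(L_j)^2=K^{j(1-2\alpha)}t^2\le2t^2. \tag{5.3}$$

The *influence* of a slab $W$ is $\operatorname{Inf}(W)=\mathbb E\operatorname{Var}(F\mid\xi_{W^c})$. Put $\Sigma_j=\sum_{W\in\mathcal P_j}\operatorname{Inf}(W)$. By Lemma 5.3, $\operatorname{Inf}(W)\le Rt(L_j)^2$ for $W\in\mathcal P_j$. In particular, $\Sigma_J\le Rt^2$.

For $W\in\mathcal P_j$, write $\mathbb E_W=\mathbb E[\,\cdot\mid\xi_{W^c}]$. For $S\in\mathcal P_{j+1}$ with $S\subset W$, put
$$\Pi_SX=\mathbb E[X\mid\xi_{W^c},\xi_S]-\mathbb E_WX.$$
Given $\xi_{W^c}$, expand $F=\sum_AF_A$ in the orthogonal Efron–Stein decomposition [1], indexed by sets $A$ of slabs $S\subset W$. Then
$$\operatorname{Inf}(W)=\sum_{A\ne\emptyset}\|F_A\|_2^2,\qquad\sum_S\operatorname{Inf}(S)=\sum_A|A|\,\|F_A\|_2^2,\qquad F_{\{S\}}=\Pi_SF.$$
Consequently,
$$2\operatorname{Inf}(W)\le\sum_{S\subset W}\operatorname{Inf}(S)+\sum_{S\subset W}\|\Pi_SF\|_2^2. \tag{5.4}$$
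The next lemma says that the last sum is negligible.

**Lemma 5.4.** *For $1\le j<J$,*
$$\sum_{W\in\mathcal P_j\text{ interior}}\ \sum_{S\subset W}\|\Pi_SF\|_2^2\le Rm^{-1/2}t^2.$$

Assume this for the moment. The two end slabs of $\mathcal P_j$ have influence at most $Rt(L_j)^2\le RK^{-0.8}t^2$. So (5.4) gives
$$\Sigma_j\le\tfrac12\Sigma_{j+1}+Rm^{-1/2}t^2.$$
Iterating, and using the Efron–Stein inequality, we get
$$\operatorname{Var}F\le\Sigma_1\le R\,2^{-J/2}t^2.$$
Since $R\le\exp(CJ^{3/4})$, Proposition 5.1 follows. ∎

### 5.3. Proof of Lemma 5.4

Write $L=L_j$, $\ell=L/m^5$ and $\theta=t(\ell)$, so that $\theta\le m^{-2}t(L)$. Divide $[0,H(x)]$ into $n/\ell=K^jm^5$ equal intervals, and call the corresponding slabs *groups*. An interior $W$ consists of $m^5$ groups, and each of these consists of $m^5$ slabs $S$.

Let $(h',\|\cdot\|')$ be adapted to $(x',\theta)$, where $x'=(\ell/n)x$, and let $g'=\mu-h'$. Because $d\ge2$ and $H$ has bounded integer coefficients, $\ker H$ contains a nonzero lattice vector of bounded length. Choose an integer multiple $z$ of it with $\theta\le\|z\|'\le2\theta$. Then $|z|\le C\ell$, and translation by $z$ preserves every slab.

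Choose a linear functional $q$ with $q(z)=1$ and $|q(v)|\le\|v\|'/\theta$ for all $v$. Set
$$Q_a=\{y\in\mathbb Z^d:\lfloor q(y)\rfloor\equiv a\bmod m\},\qquad a\in\mathbb Z/m\mathbb Z.$$

**Step 1: sliding a slab sideways changes little.** Fix an interior $W$. For $0\le i\le m$, let $\xi^{(i)}_y=\xi_{y+iz}$ for $y\in W$ and $\xi^{(i)}_y=\xi_y$ elsewhere. Put
$$F^{(i)}=F(\xi^{(i)}),\qquad\bar F=\frac1m\sum_{i=1}^mF^{(i)}.$$
With $\lambda=4dm$, Lemma 4.1(ii) gives
$$\mu(\lambda x'+iz)+\mu(\lambda x'-iz)\le2\mu(\lambda x')+4\lambda\theta. \tag{5.5}$$
The same inequality holds with $g$ in place of $\mu$. Since $\lambda\theta\le t$ and $\lambda\ell\le n$, it follows that $\|\lambda x'\pm iz\|\le Ct$.

Let $v=\lambda x'+2w$ and $\zeta=\lfloor v\rfloor$. Insert $\zeta$ into $\xi$ at both boundaries of $W$, and call the result $\xi^+$. Let $F^+=T(0,x+2\zeta;\xi^+)$.

Lemma 5.2 applies to the pair $\xi^{(i)},\xi^+$, with $\zeta_1=\zeta+iz$, $\zeta_2=2\zeta$ and $u=m\ell$. By (5.5), when the environments involved are good,
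$$F^+\le\min\{F,F^{(i)}\}+2\mu(v)+Rm\theta.$$
On the other hand, (5.1) and $t\ell/n\le\theta$ give
$$\mathbb EF^+\ge\mathbb EF+2\mu(v)-Rm\theta.$$
Environments that are not good contribute at most $Ck^{-75}t\le\theta$ to these expectations. Since $F$ and $F^{(i)}$ have the same mean, we conclude that
$$\mathbb E|F-F^{(i)}|=2\,\mathbb E\big[F-\min\{F,F^{(i)}\}\big]\le Rm\theta\le Rt(L)/m.$$
Lemma 5.3 upgrades this to $\mathbb E(F-F^{(i)})^2\le Rt(L)^2/m$. By orthogonality and (5.3),
$$\sum_W\sum_{S\subset W}\|\Pi_S(F-\bar F)\|_2^2\le Rt^2/m. \tag{5.6}$$

**Step 2: a chain visits few of the sets $Q_a$.** In each good environment, select a chain from $0$ to $x$ by a fixed rule. For a group $G$, let $V_{G,a}$ be the indicator that the environment is good and that this chain comes within distance $n^{0.01}$ of $G\cap Q_a$. Put $\nu_G=\sum_aV_{G,a}$. We claim that
$$\sum_G\nu_G\le Rn/\ell. \tag{5.7}$$

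Among the chain points within distance $n^{0.01}$ of $G$, choose $y_G$ and $y'_G$, in order along the chain, to maximize $|q(y_G')-q(y_G)|$. Then
$$\nu_G\le4+\|y'_G-y_G\|'/\theta.$$
Now consider only every second group. By (5.2), the points $0,\dots,y_G,y_G',\dots,x$ occur in this order along the chain, and consecutive ones are within distance $C\ell$. For consecutive points $y,y'$, (4.3) and $\|w\|'\le g'(w)\le2\theta$ give
$$T(y,y')-h'(y'-y)\ge g'(y'-y+w)-g'(w)-R\theta\ge\|y'-y\|'-R\theta.$$
The left-hand sides add up to
$$F-h'(x)\le g'(x)+\sigma t\le R\theta n/\ell.$$
Summing over both parities of groups proves (5.7).

**Step 3: the averaged variable.** Fix $S\subset G\subset W$. Write $t_1=t(L/K)$ and $\bar\nu=\mathbb E_W\nu_G$.

Resample the environment in $S\cap Q_a$, and mark the resulting quantities with a prime. If both environments are good and $V_{G,a}=V_{G,a}'=0$, then each selected chain takes the same time in the other environment, so $F=F'$. Hence Lemma 5.3 gives
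$$|F-F'|\le Rt_1(V_{G,a}+V'_{G,a})+Z,\qquad\mathbb EZ^2\le Ck^{-15}t^2.$$
Average over the other slabs of $W$. Up to an error satisfying the same bound as $Z$, we get
$$|\Pi_SF-(\Pi_SF)'|\le Rt_1\big(2\mathbb E_WV_{G,a}+|\Pi_SV_{G,a}|+|(\Pi_SV_{G,a})'|\big).$$

The variable $\Pi_SF^{(i)}$ is $\Pi_SF$ evaluated at $\xi^{(i)}$. Resampling $S\cap Q_a$ in $\xi$ amounts to resampling $S\cap Q_{a-i}$ in $\xi^{(i)}$. When we average over $i$, the terms $\mathbb E_WV_{G,a-i}$ average to $\bar\nu/m$, because they depend only on $\xi_{W^c}$.

Apply the Efron–Stein inequality to the $m$ independent families $\xi_{S\cap Q_a}$, conditionally on $\xi_{W^c}$. With Jensen's inequality, this gives
$$\mathbb E_W(\Pi_S\bar F)^2\le Rt_1^2\Big(\frac{\bar\nu^2}m+\sum_a\mathbb E_W(\Pi_SV_{G,a})^2\Big)+Z_S, \tag{5.8}$$
where $Z_S\ge0$ and $\mathbb EZ_S\le Cmk^{-15}t^2$. Bessel's inequality gives
$$\sum_{S\subset G}\sum_a\mathbb E_W(\Pi_SV_{G,a})^2\le\sum_a\mathbb E_WV_{G,a}=\bar\nu. \tag{5.9}$$
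Also, by Jensen's inequality and Lemma 5.3, after enlarging $Z_S$,
$$\mathbb E_W(\Pi_S\bar F)^2\le\mathbb E_W\operatorname{Var}(F\mid\xi_{S^c})\le Rt_1^2+Z_S. \tag{5.10}$$

Use (5.8) and (5.9) when $\bar\nu\le\sqrt m$, and use (5.10) otherwise. A group contains $m^5$ slabs, so in both cases
$$\sum_{S\subset G}\mathbb E_W(\Pi_S\bar F)^2\le Rt_1^2\,m^{4.5}\,\bar\nu+\sum_{S\subset G}Z_S.$$
Take expectations and sum over the groups in all interior $W$. By (5.7) and (5.3),
$$\sum_W\sum_{S\subset W}\|\Pi_S\bar F\|_2^2\le Rm^{-1/2}K^{j+1}t(L_{j+1})^2+Cmk^{-14}t^2\le Rm^{-1/2}t^2.$$
Together with (5.6), this proves Lemma 5.4 and completes the proof of Theorem 1.1. ∎
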